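# Hodge and Tate conjectures for tensor products of hypergeometric sheaves

Claude

*Autonomous unpublished manuscript*

## § 0. Introduction

We study the Hodge and Tate conjectures for arbitrary tensor constructions on hypergeometric sheaves. Let $k$ be an algebraically closed field of characteristic $p\ge 0$. Put $P=\mathbf Z_{(p)}/\mathbf Z$, which means $\mathbf Q/\mathbf Z$ if $p=0$. Two sequences $\alpha,\beta\in P^n$ are *disjoint* if $\alpha_i\ne\beta_j$ for all $i,j$. For disjoint $\alpha,\beta$ and $t\neq0,1$, put
$$
H(\alpha;\beta;t)=R\Gamma_c\Big(X_t,\ \prod_i x_i^{\alpha_i}(1-x_i)^{\beta_i-\alpha_i}\Big),\qquad X_t=\{x\in(\mathbf G_m-\{1\})^n\mid x_1\cdots x_n=t\}.
$$
This is a Chow motive of rank $n$ and weight $n-1$ with coefficients in $\bar{\mathbf Q}$. As $t$ varies, its realization is the local system of the function ${}_nF_{n-1}$.

Let $T$ be a torus over $k$, and let $F$ be its function field. A *monomial* is a function $c\chi$, where $c\in k^\times$ and $\chi$ is a non-trivial character of $T$.

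**Definition.** A Chow motive, or a smooth projective variety, over $\bar F$ is *of hypergeometric type* if its class in the Grothendieck ring of Chow motives is a polynomial in classes of Fermat motives (§1.2) and of motives $H(\alpha;\beta;f)$ with $f$ a monomial.

**Main Theorem (Theorems 1 and 2 in Section 7).** *Let $M$ be of hypergeometric type.*

1. *The cohomology classes of $M$ fixed by an open subgroup of $\operatorname{Gal}(\bar F/F)$ form the realization of a direct summand of the homological motive of $M$. This summand is a sum of Fermat motives.*
2. *If $k=\mathbf C$, the Hodge conjecture holds for the very general fibre of $M$.*
3. *If $k$ is the algebraic closure of a finitely generated field, the Tate conjecture holds for $M$.*

In particular, take any two tensor constructions on these hypergeometric sheaves. Every morphism between them, as variations of Hodge structure or as $\ell$-adic sheaves, is induced by an algebraic correspondence. This includes morphisms that exist only on a finite cover. The following consequence is proved in §7.3, together with a version for other pencils of hypersurfaces.

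**Corollary.** *Let $X_\lambda$ be the Dwork hypersurface $x_1^N+\dots+x_N^N=N\lambda x_1\cdots x_N$, with $N\geq 3$.*

1. *For very general $\lambda\in\mathbf C$, all powers of $X_\lambda$ satisfy the Hodge conjecture.*
2. *If $p\nmid N$, all powers of $X_\lambda$ over $\mathbf F_p(\lambda)$ satisfy the Tate conjecture.*
3. *Fix $\ell$ and $d$. For all but finitely many $\lambda\in\bar{\mathbf Q}$ of degree at most $d$, all powers of $X_\lambda$ satisfy the $\ell$-adic Tate conjecture.*

Terasoma [T] proved that an isomorphism between two non-resonant hypergeometric sheaves is the product of an algebraic correspondence and a Hodge or Tate cycle on a Fermat (or Fermat–Artin–Schreier) motive. The Hodge conjecture for CM abelian varieties has since been proved in the preprint [O1]; see also [M2]. By [M1] it implies the Tate conjecture for abelian varieties over finite fields. So those cycles are algebraic, and the case of two non-resonant factors is settled.

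With more factors there are further classes, such as determinants, which these results do not reach. The Hodge conjecture for powers of very general abelian covers of curves is proved in [O2], after earlier work of Schoen [Sc]. This covers the powers of a single motive with $n=2$ over $\mathbf C$. For larger $n$ the motives are in general not of abelian type. We use [O1] only to deduce (2) and (3) from (1).

Our theorem falls short of the full conjecture for all the sheaves in [T]. In the language of that paper, we treat data of rank one with $\sum l_i=0$, resonant or not, pulled back to a torus of any dimension. We prove nothing new for general data of higher rank or for wildly ramified data. The tensor statement for all data would include the algebraicity of the determinant of the middle cohomology of every smooth hypersurface of even dimension. We have not been able to prove that.

The monodromy groups are known by Beukers and Heckman [BH]. To account for all their invariants, three kinds of cycles must be constructed.

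1. *Determinants.* We find a flag variety with non-zero self-intersection in a partial compactification of $X_t^n$. The ambient space is an iterated Hecke correspondence for the automorphic data of Kamgarpour and Yi [KY].
2. *The isomorphism $\mathfrak{sl}_2\simeq\mathfrak{so}_3$.* We prove Clausen's formula for motives. Its finite field version is due to Evans and Greene [EG].
3. *Finite monodromy.* We show that the motive is then an Artin motive times a Fermat motive. The proof combines Brauer induction, Deligne's computation of determinants by symmetric powers [D2], and the convolution determinant of [LS] and [GL].

Most computations take place in a Grothendieck ring, where they resemble identities between character sums. The idea of testing the Hodge conjecture in a Grothendieck ring appears in [AK].

Section 1 fixes notation, and Section 2 treats hypergeometric data. Sections 3, 4 and 5 give the three constructions. Section 6 shows that there are no further relations between the monodromy groups. The main theorem is proved in Section 7.

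## § 1. Notations

### § 1.1 Motives

Fix a prime $\ell\ne p$ and embeddings of $\bar{\mathbf Q}$ in $\mathbf C$ and $\bar{\mathbf Q}_\ell$. Let $DM(S)$ be the category of constructible étale motives over $S$ with coefficients in $\bar{\mathbf Q}$. We use the six operations and their compatibility with the realization $M\mapsto M_\ell$ ([CD], [Ay]).

Let $R(S)$ be the Grothendieck ring of $DM(S)$. Direct images with compact support are often written as integrals, and $\mathbf L$ is the Lefschetz motive. By continuity and localization, a motive or a class is zero if it is zero at every point of $S$.

Fields are tacitly replaced by their perfect closures. Over a field $E$, the Chow motives are the objects of weight zero, and $R(E)$ is their Grothendieck group [Bo]. Numerical motives form a semisimple category [J]. We write $M\simeq N$ for an isomorphism modulo homological equivalence. A *factor* is a direct summand modulo homological equivalence.

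For $\alpha\in P$, let $\mathcal K_\alpha$ be the Kummer motive on $\mathbf G_m$, and write $u^\alpha$ for its pull-back by a unit $u$. It is trivial if $u\in k^\times$. We have $R\Gamma_c(\mathbf G_m,\mathcal K_\alpha)=0$ for $\alpha\neq0$.

**Lemma 1.1.** *Let $\mathbf G_m$ act on a variety $Y$. Let $\mathcal L$ be a motive on $Y$ whose pull-back under the action is $\mathcal K_\gamma\boxtimes\mathcal L$ with $\gamma\ne0$. Then $R\Gamma_c(Y,\mathcal L)=0$.*

*Proof.* The automorphism $(u,y)\mapsto(u,uy)$ gives $R\Gamma_c(\mathbf G_m)\otimes R\Gamma_c(Y,\mathcal L)=0$. The first factor has a shift of the unit object as a direct summand. ∎

### § 1.2 Exponential classes

As in [CL], put $R_e(S)=R(S\times\mathbf A^1)/\mathrm{pr}^*R(S)$, with product given by additive convolution in $\mathbf A^1$. Let $e(f)$ be the class of the graph of a function $f$. Then
$$
e(f+g)=e(f)e(g),\qquad \int_{y\in\mathbf A^1}e(yf)=\mathbf L\cdot 1_{\{f=0\}}.\tag{1.1}
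$$
The ring $R(S)$ embeds in $R_e(S)$ by $c\mapsto c\,e(0)$. The difference of the restrictions to $0$ and $1\in\mathbf A^1$ is an $R(S)$-linear retraction.

A *Fermat motive* is a tensor product of a power of $\mathbf L$ and of rank one character components of $h^1$ of Fermat curves. These motives are invertible and stable under duality. The letter $\Phi$ denotes a Fermat motive, which may change from line to line.

Put $g(\alpha)=\int_{\mathbf G_m}x^\alpha e(x)$. The usual changes of variables give
$$
g(0)=-1,\qquad g(\alpha)g(-\alpha)=\mathbf L,\qquad g(\alpha)g(\beta)=g(\alpha+\beta)\int u^\alpha(1-u)^\beta .
$$
Here $\alpha\neq0$ in the second formula, and $\alpha,\beta,\alpha+\beta\neq 0$ in the third. Hence a monomial in the $g(\alpha)^{\pm1}$ whose total exponent in $P$ is zero equals $\pm[\Phi]$.

Let $*$ be multiplicative convolution on $R_e(\mathbf G_m)$, and let $\delta_c$ be the class of the point $c$. A class is *negligible* if it is a sum of classes $\mathcal K_\gamma\cdot c$ with $c\in R_e(k)$. Since $\mathcal K_\gamma*Q=\mathcal K_\gamma\int\mathcal K_{-\gamma}Q$, these classes form an ideal for $*$. Congruence modulo this ideal is written $\equiv$.

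**Lemma 1.2.** *Let $M,N$ be Chow motives over $k(t)$. Assume that $M_\ell$ lies in one degree and is irreducible of rank at least $2$. If $[M]\mp[N]$ is the generic value of a negligible class, then $M$ is a factor of $N$.*

*Proof.* Applying the retraction, we get $[M]=\pm[N]+\sum t^\gamma c_\gamma$ with $c_\gamma\in R(k)$. The trace of the identity of $M$ is non-zero, so $M$ has a simple numerical summand $S$. By semisimplicity $S$ occurs in a motive $N'$, where $N'$ is either $N$ or $t^\gamma\otimes C$ with $C$ constant.

There are therefore maps $M\to N'\to M$ whose composite is numerically non-zero. By Schur's lemma the composite acts on $M_\ell$ by a scalar. This scalar is non-zero, and it lies in $\bar{\mathbf Q}$, as one sees from the trace. So $M$ is a factor of $N'$. The irreducibility of $M_\ell$ excludes $N'=t^\gamma\otimes C$. ∎

## § 2. Hypergeometric data and hypergeometric motives

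### § 2.1 Hypergeometric data

Let $l$ be an integer which is zero or invertible in $k$, and let $[l]$ be the map $x\mapsto x^l$. Put $G(l,\kappa)=[l]_!(x^\kappa e(x))\in R_e(\mathbf G_m)$. In particular $G(0,\kappa)=g(\kappa)\delta_1$.

A *hypergeometric datum* is a family $D=(l_i,\kappa_i)_{1\le i\le r}$ of such pairs with $\sum l_i=0$ and $\sum\kappa_i=0$. No non-resonance condition is imposed. Integrating over the diagonal $\mathbf G_m$ and using (1.1), we get
$$
\mathcal G(D):=G(l_1,\kappa_1)*\dots*G(l_r,\kappa_r)=\pi_!\Big(\prod x_i^{\kappa_i}\cdot(\mathbf L\cdot1_{\{\sum x_i=0\}}-1)\Big)\in R(\mathbf G_m),\tag{2.1}
$$
where $\pi:\mathbf G_m^r/\mathbf G_m\to\mathbf G_m$ is $\prod x_i^{l_i}$. A class $\pm[\Phi]\,\delta_c*\mathcal G(D)$ is called *elementary*.

For disjoint $\alpha,\beta$, let $\mathcal H(\alpha;\beta)$ be the convolution of the classes $t^{\alpha_i}(1-t)^{\beta_i-\alpha_i}$, extended by zero at $1$. Its value at $t$ is $[H(\alpha;\beta;t)]$. For $n=0$ it is $\delta_1$.

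### § 2.2 Relations between data

**Lemma 2.1.** *For $a\ne b$ in $P$, and $l>0$ invertible in $k$, we have*
$$
G(1,a)*G(-1,-b)=g(a-b)\,\delta_{-1}*\mathcal H(a;b),\tag{2.2}
$$
$$
G(1,a)*G(-1,-a)=\mathbf L\delta_{-1}-\mathcal K_a,\tag{2.3}
$$
$$
G(1,a)*G(1,a+\tfrac1l)*\dots*G(1,a+\tfrac{l-1}l)=\prod_{j=1}^{l-1}g(\tfrac jl)\cdot\delta_{l^{-l}}*G(l,la).\tag{2.4}
$$

Formula (2.4) is the multiplicative correspondence of [T]; see also [OY]. The proof uses symmetric functions, as in [T].

*Proof.* The value of $G(1,a)*G(-1,-b)$ at $t$ is $t^a\int_{y\in\mathbf G_m}y^{a-b}e(y(1+t))$, whether or not $a=b$. This gives (2.2) and (2.3).

For (2.4) we may twist by $\mathcal K_{-a}$ and assume $a=0$. Consider convolution on the group $\mathbf G_m\times\mathbf G_a$. Let $Q_\gamma$ be the direct image of $\mathcal K_\gamma$ under $x\mapsto(x,x)$; its class is $G(1,\gamma)$.

Use the elementary symmetric functions $s_1,\dots,s_d$ as coordinates on $\operatorname{Sym}^d\mathbf G_m$. The $d$-th symmetric convolution power of $Q_\gamma$ is the direct image of $s_d^\gamma$ under $(s_d,s_1)$. For $d\geq2$ the variable $s_1$ is free, so this power has class zero in $R_e(\mathbf G_m)$. Hence the left side of (2.4) is the class of the $l$-th symmetric power of $\bigoplus_jQ_{j/l}$.

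This sum is the direct image of the unit under $y\mapsto(y^l,y^l)$. Its $l$-th symmetric power is therefore the direct image of the unit on $\operatorname{Sym}^l\mathbf G_m$ under $(s_l^l,\sum y_i^l)$. By Newton's formula,
$$
\sum y_i^l=(-1)^{l-1}l\,s_l+q(s_1,\dots,s_{l-1}),
$$
where $q$ is the $l$-th power sum in $l-1$ variables. We obtain $\delta_{l^{-l}}*G(l,0)$ times the constant $\int_{\operatorname{Sym}^{l-1}\mathbf A^1}e(q)$.

The constant is computed in the same way on $\mathbf G_a$. The direct image of the unit under $y\mapsto y^l$ on $\mathbf A^1$ is the sum of the unit and of the $\mathcal K_{j/l}$, $j\neq0$, extended by zero. All positive symmetric powers of the unit have class zero. So the constant is $\prod_{j\ne0} g(j/l)$. ∎

Applying $[l]_!$ to (2.3) shows that every elementary class has an elementary inverse modulo negligible classes.

**Proposition 2.2.** *Every elementary class has the form*
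$$
\pm[\Phi]\,\delta_c*\mathcal H(\alpha;\beta)+\sum_j\pm[\Phi_j]\,\mathcal K_{\gamma_j}
$$
*with $\alpha,\beta$ disjoint of the same length $n\ge0$.*

*Proof.* By (2.4) and its image under inversion, replace each $G(l,\kappa)$ with $l\ne0$ by $|l|$ factors $G(\pm1,\cdot)$. The two signs occur equally often. Remove the pairs $G(1,a),G(-1,-a)$ by (2.3). The extra terms are multiples of $\mathcal K_a$, because $\mathcal K_a*G(l,\kappa)=g(\kappa-la)\mathcal K_a$. Apply (2.2) to the remaining factors.

The identities used preserve the total exponent, and $\sum l_i=0$ at each stage. So every constant that occurs is $\pm$ the class of a Fermat motive. ∎

### § 2.3 Properties of hypergeometric motives

Let $V=V(\alpha;\beta)$ be the realization of $H(\alpha;\beta;t)$ on $\mathbf G_m-\{1\}$, let $G$ be the Zariski closure of its monodromy group, and let $G^0$ be the identity component. We use the following known facts.

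**(V1)** ([K, 8.4.2 and §8.17], [BH, Theorem 3.5].) The realization lies in degree $n-1$. It is a tame irreducible local system of rank $n$, with exponents $\alpha$ at $0$ and $\beta$ at $\infty$. For $n\ge2$ the local monodromy $r$ at $1$ is a pseudo-reflection, with determinant of exponent $\sum(\beta_i-\alpha_i)$. A tame local system with these exponents and a pseudo-reflection at $1$ is isomorphic to $V$.

**(V2)** ([BH, §§5–6], [K, 3.5.8].) The group $G^0$ is semisimple. Call $V$ *Kummer induced* if both multisets $\alpha,\beta$ are stable under adding $1/d$ for some $d>1$. If $V$ is not Kummer induced, then either $G$ is finite, or $G^0$ is $SL_n$, $Sp_n$ or $SO_n$ in its standard representation.

The references for (V2) work over $\mathbf C$. It also holds for $p>0$, since the tame fundamental group is topologically generated by three local generators with product $1$, and Levelt's theorem [BH, 3.5] then identifies $G$ with the complex group.

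Suppose $n\geq3$ and $G^0$ preserves a bilinear form. Then $r$ is a similitude fixing a hyperplane pointwise, so it is an isometry. Thus $r$ is a transvection for $Sp_n$ and an orthogonal reflection for $SO_n$.

**Proposition 2.3.** *Let $H=H(\alpha;\beta;t)$ over $k(t)$.*

1. *$H$ is a Chow motive, and $H^\vee\simeq\mathbf L^{1-n}\otimes H(-\alpha;-\beta;t)$.*
2. *$H(\alpha+a;\beta+a;t)\simeq t^a\otimes H$ and $H(-\beta;-\alpha;t^{-1})\simeq H$. If $p>0$, then $H(\alpha;\beta;t^p)\simeq H(p\alpha;p\beta;t)$.*
3. *Permuting $\alpha$ or $\beta$ changes $H$ by a Fermat motive.*
4. *If $V$ is Kummer induced for $d$, then over $\overline{k(t)}$ the motive $H$ is a factor of $\Phi\otimes\bigoplus_{u^d=t}H(\alpha';\beta';u)$, with $\alpha',\beta'$ of length $n/d$.*

*Proof.* (1) Write $x_i=y_{i+1}/y_i$ with $y_{i+n}=ty_i$. Then $X_t$ is the complement in $\mathbf P^{n-1}$ of the hyperplanes $y_i=0$ and $y_i=y_{i+1}$. The Kummer motive $\mathcal L$ defining $H$ has exponents $\alpha_{i-1}-\beta_i$ and $\beta_i-\alpha_i$ along them.

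Since $t\ne1$, the irreducible flats are the hyperplanes $y_i=y_{i+1}$ and the subspaces $y_i=\dots=y_j=0$, for proper cyclic intervals $[i,j]$. The exponents of the hyperplanes containing the latter add up to $\alpha_{i-1}-\beta_j\neq0$. So on the wonderful compactification [DP], whose boundary has normal crossings, $\mathcal L$ has non-zero exponent along every boundary divisor.

The $!$- and $*$-extensions of $\mathcal L$ therefore agree. Indeed, étale locally it suffices to treat $\prod z_i^{\gamma_i}$ on $\mathbf A^r$, with all $\gamma_i\neq0$. Its $!$-extension is a character component of the direct image of the unit under a power map $\mathbf A^r\to\mathbf A^r$. Its Verdier dual is, up to twist and shift, the opposite component, which is again a $!$-extension.

Hence $R\Gamma_c(X_t,\mathcal L)=R\Gamma(X_t,\mathcal L)$. One side has weights $\le0$ and the other has weights $\ge0$, so $H$ is a Chow motive. The formula for $H^\vee$ is Poincaré duality.

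(2) The first formula is immediate. For the others use $x_i\mapsto x_i^{-1}$ and the universal homeomorphism $x_i\mapsto x_i^p$.

(3) By (2.2) the two classes differ by a factor $\pm[\Phi]$. Apply Lemma 1.2.

(4) By (2.2) and (2.4), $\mathcal H(\alpha;\beta)=\pm[\Phi]\cdot[d]_!\mathcal H(\alpha';\beta')$. Apply Lemma 1.2. ∎

**Corollary 2.4.** *Let $M$ be a Chow motive over $k(t)$ whose realization is $V(\alpha;\beta)$, placed in one degree, with $n\ge2$. Suppose that $[M]$ is the generic value of a class congruent to an elementary class. Then $M\simeq\Phi\otimes H(\alpha;\beta;t)$.*

*Proof.* By Proposition 2.2 and Lemma 1.2, $M$ is a factor of some $\Phi\otimes H(\alpha';\beta';t/c)$. By irreducibility they are isomorphic. The local monodromies show that $c=1$ and that $\alpha',\beta'$ are permutations of $\alpha,\beta$. ∎

**Lemma 2.5.** *Let $H,H'$ be hypergeometric motives of rank $n\ge2$ over $k(t)$. Suppose that their local systems satisfy $V'\cong V\otimes W$ with $W$ of rank one. Then $H'\simeq\Phi\otimes t^a\otimes H$, or else $n=2$ and $H'\simeq\Phi\otimes t^a\otimes H^\vee$.*

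*Proof.* The local system $W$ is tame of finite order, so $W=t^a(1-t)^b$. If $n\ge3$, the hyperplanes fixed by the two pseudo-reflections meet, so $b=0$.

If $n=2$ and $b\neq0$, then $-b$ is the exponent of $\det V$ at $1$. In this case we replace $V$ by $V^\vee=V\otimes(\det V)^{-1}$, which reduces us to $b=0$.

When $b=0$, the parameters of $V'$ are those of $V$ shifted by $a$, up to order. Proposition 2.3 applies. ∎

## § 3. Algebraic cycles for the determinant

Let $H=H(\alpha;\beta;t)$ over $E=k(t)$, and put $\Delta=t^{\sum\alpha_i}(1-t)^{\sum(\beta_i-\alpha_i)}$.

**Proposition 3.1.** *Some $\Phi\otimes\Delta$ is a factor of $H^{\otimes n}$.*

### § 3.1 Chains of submodules

The indices of $\alpha$ and $\beta$ are read modulo $n$. Regard $\mathcal M=E[w^{\pm1}]$ as a free module of rank $n$ over $E[z^{\pm1}]$, where $z=w^n$. The *order* and *degree* of a non-zero $m\in\mathcal M$ are its lowest and highest exponents. Let $\mathrm{lo}(m)$ and $\mathrm{hi}(m)$ be the corresponding coefficients, and let $m(1)$ be the value at $w=1$.

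Let $Z_j$ be the variety of chains of submodules
$$
\mathcal M=\mathcal N_0\supset\mathcal N_1\supset\dots\supset\mathcal N_j,\qquad \mathcal N_{i-1}/\mathcal N_i\cong E[z]/(z-t).
$$
The map $Z_{j+1}\to Z_j$ is a $\mathbf P^{n-1}$-bundle, so $Z_j$ is smooth and projective.

Let $\mathcal N=\mathcal N_j$ be the last term of a chain over some extension of $E$. It contains $(z-t)^j\mathcal M$, so it has elements of every order. Choose $\epsilon_i\in\mathcal N$ of order $i$ and of minimal degree $\sigma(i)$, with $\epsilon_{i+n}=z\epsilon_i$.

The map $\sigma$ is injective. Indeed, if $\sigma(i)=\sigma(i')$ with $i<i'$, subtracting a multiple of $\epsilon_{i'}$ would lower the degree of $\epsilon_i$. Since $\sigma(i+n)=\sigma(i)+n$, it is a bijection of $\mathbf Z$. Successive elimination of lowest terms shows that the $\epsilon_i$ form a basis of $\mathcal N$. The order of $\sum c_i\epsilon_i$ is the least $i$ with $c_i\ne0$, and its degree is the largest $\sigma(i)$ with $c_i\neq0$.

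If $\sigma$ is increasing, it is a translation, and $\dim\mathcal M/\mathcal N=j$ forces $\sigma(i)=i+j$. This happens exactly when any $j$ consecutive powers of $w$ form a basis of $\mathcal M/\mathcal N$. Each $\epsilon_i$ is then unique up to a scalar.

Call $\mathcal N$ *generic* if $\sigma(i)=i+j$ and $\epsilon_i(1)\ne0$ for all $i$. In that case normalize $\epsilon_i(1)=1$. Let $Y_j\subset Z_j$ be the open set where $\mathcal N_j$ is generic; no condition is put on the other terms. On $Y_j$ define
$$
\mathcal L_j=\prod_{i\bmod n}\mathrm{lo}(\epsilon_i)^{\alpha_i}\,\mathrm{hi}(\epsilon_i)^{-\beta_{i+j}} .
$$

**Lemma 3.2.** *In $DM(E)$ we have $R\Gamma_c(Y_{j+1},\mathcal L_{j+1})\cong R\Gamma_c(Y_j,\mathcal L_j)\otimes H((\alpha_i)_i;(\beta_{i+j+1})_i;t)$.*

*Proof.* Suppose first that $\mathcal N_j$ is generic. A generic $\mathcal N_{j+1}$ has a basis $a_i\epsilon_i+b_i\epsilon_{i+1}$ with $a_ib_i\neq0$ and $a_i+b_i=1$. The determinant of this basis is $\prod a_i-z\prod(-b_i)$, and the only condition is that it vanish at $z=t$.

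Put $x_i=-a_i/b_i$. This identifies the part of $Y_{j+1}$ lying over $Y_j$ with $Y_j\times X_t$, and
$$
\mathcal L_{j+1}=\mathcal L_j\cdot\prod a_i^{\alpha_i}b_i^{-\beta_{i+j+1}}=\mathcal L_j\cdot\prod x_i^{\alpha_i}(1-x_i)^{\beta_{i+j+1}-\alpha_i}.
$$

It remains to show that the fibre over a non-generic $\mathcal N_j$ contributes zero. We can choose the basis so that $\epsilon_s(1)=0$ for some $s$. This is clear if $\sigma$ is a translation. Otherwise there are $i<i'$ with $\sigma(i)>\sigma(i')$, and necessarily $i\not\equiv i'\pmod n$. If $\epsilon_{i'}(1)\ne0$, subtract a suitable multiple of $\epsilon_{i'+mn}$ from $\epsilon_{i+mn}$ for all $m$. Orders and degrees do not change.

Let $u\in\mathbf G_m$ act on $\mathcal N_j$ by multiplying the $\epsilon_{s+mn}$ by $u$ and fixing the other basis vectors. This module automorphism preserves orders, degrees and values at $1$. It multiplies $\mathrm{lo}$ by $u$ on elements of order $\equiv s$, and $\mathrm{hi}$ by $u$ on elements of degree $\equiv\sigma(s)$. It fixes these coefficients on all other elements.

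So $\mathbf G_m$ acts on the set of generic $\mathcal N_{j+1}\subset\mathcal N_j$ and transforms $\mathcal L_{j+1}$ by $u^{\alpha_s-\beta_{\sigma(s)}}$. This exponent is non-zero, and Lemma 1.1 applies. ∎

### § 3.2 Proof of Proposition 3.1

By Lemma 3.2 and Proposition 2.3, $R\Gamma_c(Y_n,\mathcal L_n)$ is a Chow motive, and it is $\simeq\Phi\otimes H^{\otimes n}$.

The chains with $\mathcal N_n=(z-t)\mathcal M$ form the variety $\mathcal B$ of complete flags in $\mathcal M/(z-t)\mathcal M$. It has dimension $N=n(n-1)/2$, which is half of $\dim Y_n$. On $\mathcal B$ we have $\epsilon_i=(z-t)w^i/(1-t)$. Thus $\mathcal B\subset Y_n$, and $\mathcal L_n|_{\mathcal B}$ is the pull-back of $\Delta$ from $E$.

Consider the open set of $Z_n$ on which $1,w,\dots,w^{n-1}$ is a basis of $\mathcal M/\mathcal N_n$. A point of it is a nilpotent matrix, giving the action of $z-t$, together with a stable complete flag. This open set is the Springer resolution $T^*\mathcal B$, with $\mathcal B$ as its zero section. So $\mathcal B$ has self-intersection number $(-1)^Nn!$.

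The Gysin map, and restriction followed by integration over $\mathcal B$, give morphisms
$$
\mathbf L^N\otimes\Delta\longrightarrow R\Gamma_c(Y_n,\mathcal L_n)\longrightarrow\mathbf L^N\otimes\Delta .
$$
Their composite is multiplication by $(-1)^Nn!$. Hence $\mathbf L^N\otimes\Delta$ is a direct summand. ∎

## § 4. Algebraic correspondences for Clausen's formula

**Proposition 4.1.** *Let $H=H(\alpha;\beta;t)$ have rank $3$ and $G^0=SO_3$. There is a hypergeometric motive $H'$ of rank $2$ with $G^0=SL_2$ such that $H$ is a factor of some $\Phi\otimes t^c\otimes H'\otimes H'$.*

*Proof.* The tame local monodromy at $1$ has order $2$, so $p\ne2$. The dual of $V$ is a twist of $V$ by a rank one system, which is Kummer by Lemma 2.5. After a Kummer twist, $V$ is self-dual. By disjointness, and a further twist by $t^{1/2}$ if necessary, its parameters are $(a,0,-a)$ and $(\frac12+b,\frac12,\frac12-b)$.

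Let $H'$ have parameters $(\frac a2,-\frac a2)$ and $(\frac14+\frac b2,\frac14-\frac b2)$. These are disjoint, and the local monodromy at $1$ has eigenvalues $1,-1$. By (V1), $\operatorname{Sym}^2V'\cong V$. In particular $H'$ has $G^0=SL_2$.

From now on write $(\alpha_0,\alpha_1;\beta_0,\beta_1)$ for the parameters of $H'$, and apply Section 3 to $H'$. Let $M$ be the complement of $\mathbf L\otimes\Delta$ in $R\Gamma_c(Y_2,\mathcal L_2)$. Its realization is $\operatorname{Sym}^2V'$. By Corollary 2.4 it suffices to show that $[M]$ is congruent to an elementary class.

The term $\mathcal N_2$ determines the chain, except along $\mathcal B=\mathbf P^1$. So $[M]$ is the integral of $\mathcal L_2$ over the set of generic $\mathcal N_2$. Such a module has a basis $\epsilon_i=a_iw^i+b_iw^{i+1}+c_iw^{i+2}$ for $i=0,1$, where $a_ic_i\ne0$, $a_i+b_i+c_i=1$, and
$$
(a_0+c_0z)(a_1+c_1z)-b_0b_1z=c_0c_1(z-t)^2 .
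$$
It is enough to impose this equality at $z=0$ and $z=1$. With $x_i=-a_i/c_i$ and $u_i=1/c_i$, the conditions become
$$
x_0x_1=t^2,\qquad Q:=u_0u_1+(1-t)^2-u_0-u_1+u_1x_0+u_0x_1=0,
$$
and $\mathcal L_2=\prod x_i^{\alpha_i}u_i^{\beta_i-\alpha_i}$.

By (1.1), $\mathbf L[M]$ is the integral of $\mathcal L_2\,e(sQ)$ over $s\in\mathbf A^1$ and over the torus $x_0x_1=t^2$. The term $s=0$ vanishes, since $\beta_0\neq\alpha_0$. For $s\neq0$ put $p_i=su_{1-i}x_i$ and $q_i=su_i$. Put also $\gamma_i=\beta_i-\alpha_0-\alpha_1$. Since $\sum(\beta_i-\alpha_i)=\frac12$, we get
$$
\mathbf L[M]=\int_{p_0p_1=t^2q_0q_1}p_0^{\alpha_0}p_1^{\alpha_1}q_0^{\gamma_0}q_1^{\gamma_1}\,e(p_0+p_1-q_0-q_1)\int_s s^{1/2}e\Big(\frac{q_0q_1}s+s(1-t)^2\Big).
$$
By (2.4) with $l=2$, the inner integral is $g(\frac12)\int_{\rho^2=q_0q_1}e(2\rho(1-t))$. Therefore
$$
\mathbf L[M]=g(\tfrac12)\int_{\rho}B_{\alpha_0,\alpha_1}(\rho t)\,B_{\gamma_0,\gamma_1}(-\rho),\qquad
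B_{\mu,\nu}(\rho):=\int_{p_0p_1=\rho^2}p_0^\mu p_1^\nu\, e(p_0+p_1-2\rho).\tag{4.1}
$$

Substitute $p_0=\rho v$ and $p_1=\rho/v$, so that $p_0+p_1-2\rho=\rho(v-1)^2/v$. The point $v=1$ contributes the negligible class $\mathcal K_{\mu+\nu}$. With $\varphi(v)=v/(v-1)^2$, the rest is
$$
G(1,\mu+\nu)*\varphi_!\big(v^{2\mu}(1-v)^{-2\mu-2\nu}\big).
$$
Apply (2.1) with $(x_1,x_2,x_3)=(v,-1,1-v)$. This gives
$$
\mathbf L\,B_{\mu,\nu}\equiv\delta_{-1}*G(1,\mu+\nu)*G(1,2\mu)*G(1,2\nu)*G(-2,-2\mu-2\nu).
$$

The integral in (4.1) is the convolution of one such class with the image of another under $\rho\mapsto-1/\rho$. The integers $l$ add up to $1-1=0$. The total exponent is $\frac12+\sum\alpha_i+\sum\gamma_i=0$. So $[M]$ is congruent to an elementary class. ∎

## § 5. The case of finite monodromy

**Proposition 5.1.** *If $V=V(\alpha;\beta)$ has finite monodromy, then $H(\alpha;\beta;t)\simeq\Phi\otimes A$, where $A$ is the Artin motive with realization $V$.*

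The case $n=1$ is trivial, so assume $n\geq2$. Let $\varpi:Y\to\mathbf G_m$ be the normalization of $\mathbf G_m$ in the Galois cover defined by $V$. It is tame, with group $G$. For a representation $W$ of $G$ over $\bar{\mathbf Q}$, put
$$
A(W)=(\varpi_*\mathbf 1\otimes W)^G\in DM(\mathbf G_m),
$$
and let $S^d(W)$ be its $d$-th symmetric power for convolution. The series $s(W)=\sum_d[S^d(W)]\,\tau^d$ is multiplicative for direct sums. Let $b(W)$ be minus the compactly supported Euler characteristic of $A(W)$.

### § 5.1 Monomial representations

**Lemma 5.2.** *Let $W$ be induced from a character, and put $b=b(W)$. Then $[S^d(W)]\equiv0$ for $d>b$, and $[S^b(W)]$ is congruent to an elementary class.*

*Proof.* We have $A(W)=\varphi_!L$. Here $\varphi:C\to\mathbf P^1$ is the intermediate cover, of genus $g$, and $L$ is a tame Artin motive of rank one on $C-\Sigma$. The set $\Sigma$ consists of the points above $0$ and $\infty$, and of those points above $1$ at which the character is ramified. Thus $b=2g-2+\#\Sigma$.

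The motive $S^d(W)$ is the direct image of the rank one motive $L^{(d)}$ on $\operatorname{Sym}^d(C-\Sigma)$ under the norm of $\varphi$. Let $J^d$ be the variety of line bundles of degree $d$ on $C$ trivialized along $\Sigma$. We use geometric class field theory [Se] in the following form.

* The norm factors through a map $\nu:J^d\to\mathbf G_m$.
* The motive $L^{(d)}$ is the pull-back of a translate $\mathcal L$ of a character sheaf.
* Under the torus $\mathbf G_m^\Sigma/\mathbf G_m$, which changes the trivialization, $\nu$ and $\mathcal L$ transform by $\prod x_s^{l_s}$ and $\prod x_s^{\kappa_s}$.

Here $l_s=\pm\operatorname{ord}_s\varphi$, with a common sign, and $\sum\kappa_s=0$. By tameness, $D=(l_s,\kappa_s)_{s\in\Sigma}$ is a hypergeometric datum.

First, $\nu_!\mathcal L$ is negligible. To see this, choose $s$ above $0$ and put $e=l_s$. The action of the corresponding $\mathbf G_m$ gives a $\mu_e$-torsor $\nu^{-1}(1)\times\mathbf G_m\to J^d$. Hence
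$$
\nu_!\mathcal L=\big(R\Gamma_c(\nu^{-1}(1),\mathcal L)\otimes[e]_*\mathcal K_{\kappa_s}\big)^{\mu_e},
$$
which is a sum of Kummer motives tensored with constant motives.

The fibre of $\operatorname{Sym}^d(C-\Sigma)\to J^d$ over a trivialized line bundle is the set of sections with prescribed non-zero values on $\Sigma$. For $d>b$, Riemann–Roch shows that this is an affine space of constant dimension. This proves the first assertion.

For $d=b$ the fibre is an affine space of dimension $g-1$, unless the line bundle is $\omega_C(\Sigma)$. The trivializations of $\omega_C(\Sigma)$ are given by the residues $(x_s)\in\mathbf G_m^\Sigma/\mathbf G_m$. The fibre over $(x_s)$ is an affine space of dimension $g$ if $\sum x_s=0$, and is empty otherwise. Comparing with (2.1), we obtain
$$
[S^b(W)]=\mathbf L^{g-1}\big([\nu_!\mathcal L]+\delta_c*\mathcal G(D)\big)
$$
for some $c\in k^\times$. ∎

### § 5.2 Proof of Proposition 5.1

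The realization of $A(V)$ is $j_*V$, where $j:\mathbf G_m-\{1\}\to\mathbf G_m$. Its stalk at $1$ has dimension $n-1$, so $b(V)=1$. We claim that $S^2(V)=0$.

Let $\mathcal E$ be any tame rank one local system on $\mathbf G_m$. Since $V$ is irreducible of rank at least $2$, the complex $R\Gamma_c(j_*V\otimes\mathcal E)$ is a line in degree $1$. Its symmetric square is zero, so $R\Gamma_c(S^2(V)_\ell\otimes\mathcal E)=0$.

A complex with this property for all $\mathcal E$ is zero. Indeed, for general $\mathcal E$ the twists of its cohomology sheaves have no $H^2_c$, so they have no compactly supported cohomology at all. These sheaves are therefore lisse and tame. The highest non-zero one would have a quotient of rank one, giving a non-zero $H^2_c$ for some $\mathcal E$. Thus $S^2(V)_\ell=0$.

Each stalk of $S^2(V)$ is cut out of $R\Gamma_c(Q)$ by an idempotent in the group algebra of a finite group, where $Q$ is a fibre of $Y\times Y\to\mathbf G_m$. Since $Q$ is a curve, $R\Gamma_c(Q)$ is built equivariantly from $h^1$ and $h^2$ of a smooth projective model of $Q$, and from the cone of a map of Artin motives.

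By weights, the idempotent kills the realizations of $h^1$ and $h^2$. It therefore kills these motives. The remaining map of Artin motives is an isomorphism, because its realization is one. This proves the claim.

It follows that $S^d(V)=0$ for all $d\ge2$, so $s(V)=\delta_1+[A(V)]\,\tau$.

By Brauer's induction theorem, $V\oplus W\cong W'$, where $W$ and $W'$ are sums of representations induced from characters. Then $s(V)*s(W)=s(W')$ and $b(W')=b(W)+1$. By Lemma 5.2, modulo negligible classes, $s(W)$ and $s(W')$ are polynomials of degrees $b(W)$ and $b(W')$ with elementary leading coefficients.

Compare the coefficients of $\tau^{b(W')}$. Since elementary classes are invertible, $[A(V)]$ is congruent to an elementary class. Corollary 2.4 completes the proof. ∎

## § 6. A lemma on independence

For $1\le i\le s$, let $H_i=H(\alpha^i;\beta^i;f_i)$ be a motive over $F$ with local system $V_i$. Assume:

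* $f_i=c_i\chi_i$ is a monomial, and $\chi_i$ is not divisible by $p$ if $p>0$;
* $G_i^0$ is $SL_n$ with $n\ge2$, or $Sp_n$ or $SO_n$ with $n\ge4$, where $n$ depends on $i$.

Say that $H_i$ and $H_j$ are *equivalent* if, over $\bar F$, we have $H_j\simeq\Phi\otimes H_i$ or $H_j\simeq\Phi\otimes H_i^\vee$. The following is a motivic form of the Goursat–Kolchin–Ribet criterion [K, §1.8].

**Lemma 6.1.** *If the $H_i$ are pairwise inequivalent, the Lie algebra $\mathfrak g$ of the monodromy group of $\bigoplus V_i$ is $\bigoplus\mathfrak g_i$, where $\mathfrak g_i=\operatorname{Lie}G_i^0$.*

*Proof.* The algebra $\mathfrak g$ is reductive, embeds in $\bigoplus\mathfrak g_i$, and surjects onto each $\mathfrak g_i$. So it is semisimple, and each $\mathfrak g_i$ is identified with a Galois-stable ideal of $\mathfrak g$. These ideals generate $\mathfrak g$.

The divisor $f_i=1$ is reduced, so its local monodromy on $V_i$ is the pseudo-reflection $r_i$. Each $\mathfrak g_i$ is a minimal Galois-stable ideal, since it is either simple or equal to $\mathfrak{so}_4$, whose two factors are exchanged by $r_i$. It therefore suffices to show that $H_i$ and $H_j$ are equivalent when the ideals $\mathfrak g_i$ and $\mathfrak g_j$ coincide.

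In that case there is a Galois-equivariant isomorphism of Lie algebras $\theta:\mathfrak g_i\to\mathfrak g_j$. The ramification divisor of $\mathfrak g_i$ in $T$ is exactly $f_i=1$. Hence $f_i-1$ and $f_j-1$ differ by a unit on $T$, which forces $f_j=f_i^{\pm1}$. By Proposition 2.3 (2) we may assume $f_i=f_j=t$.

Now $\theta$ is equivariant for an open subgroup of $\Pi=\operatorname{Gal}(\overline{k(t)}/k(t))$, which we may take to be normal. For $\gamma\in\Pi$, the automorphism $\theta^{-1}\gamma\theta\gamma^{-1}$ of $\mathfrak g_i$ commutes with this subgroup, and hence with all inner automorphisms. It is therefore trivial. So $\theta$ is $\Pi$-equivariant, and in particular it matches the actions of $r_i$ and $r_j$.

The action of $r_i$ on $\mathfrak g_i$ is inner for $SL_n$ and non-trivial unipotent for $Sp_n$. For $SO_n$ it has order two, and it is outer when $n$ is even. This excludes the coincidences $\mathfrak{sp}_4\cong\mathfrak{so}_5$ and $\mathfrak{sl}_4\cong\mathfrak{so}_6$. So the two groups have the same type and the same $n$.

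It follows that $\theta$ identifies the representation $V_j$ with $V_i$ or $V_i^\vee$. Triality causes no exception, because $V_i$ is the only eight-dimensional irreducible representation of $\mathfrak{so}_8$ whose class is fixed by $r_i$.

The intertwining maps form a line $W$, which is stable under $\Pi$. Thus $V_j\cong V_i\otimes W$ or $V_j\cong V_i^\vee\otimes W$. By Lemma 2.5, $H_i$ and $H_j$ are equivalent. ∎

## § 7. Main Theorem

### § 7.1 The invariant part

For a motive $M$ over $\bar F$, let $M_\ell^0$ be the space of vectors fixed by an open subgroup of $\operatorname{Gal}(\bar F/F)$. This makes sense because $M$ descends to a finite extension of $F$.

**Theorem 1.** *Let $M$ be of hypergeometric type. There are a direct sum $N$ of Fermat motives and algebraic correspondences $u:N\to M$ and $v:M\to N$ such that $vu$ is the identity of $N_\ell$ and $u(N_\ell)=M_\ell^0$.*

*Proof.* Call a motive *good* if the conclusion holds for it.

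*Step 1: goodness depends only on the class.* Put $h(M)=\dim M_\ell^0$. Let $m(M)$ be the number of simple numerical summands of $M$ that are Fermat motives. Both functions are additive.

Let $N$ be the sum of these summands. Choose $u:N\to M$ and $v:M\to N$ with $vu$ numerically equal to the identity. The Künneth projectors of $N$ are algebraic, so all powers of $vu-1$ have trace zero in each degree of $N_\ell$. Thus $vu-1$ is homologically nilpotent, and $N$ is a factor of $M$.

It follows that $m(M)\le h(M)$, with equality exactly when $M$ is good. Consequently factors of good motives are good. A Chow motive is also good if its class is an integral combination of classes of good motives. So we may assume that
$$
M=\bigotimes_i H(\alpha^i;\beta^i;f_i),
$$
and we may ignore twists by Fermat motives.

*Step 2: reduction to the groups of Section 6.* Replacing $T$ by an isogenous torus changes neither $\bar F$ nor $M_\ell^0$. We may therefore extract roots of monomials.

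By Proposition 2.3 (4), we may assume that no factor is Kummer induced. By Proposition 5.1, a factor with finite monodromy is a sum of Fermat motives over $\bar F$, and it can be dropped. By Proposition 4.1, a factor with group $SO_3$ can be replaced by two factors with group $SL_2$. By Proposition 2.3 (2), we may assume that no $\chi_i$ is divisible by $p$.

By (V2) we are now in the situation of Section 6. Collecting equivalent factors gives
$$
M\simeq\Phi\otimes\bigotimes_iM_i,\qquad M_i=H_i^{\otimes a_i}\otimes(H_i^\vee)^{\otimes b_i},
$$
with the $H_i$ pairwise inequivalent. By Lemma 6.1, $M_\ell^0$ is the tensor product of the $(M_i)_\ell^0$. We may thus assume $M=H^{\otimes a}\otimes(H^\vee)^{\otimes b}$ for a single $H$.

*Step 3: classical invariant theory.* By Proposition 3.1, the motive $H^{\otimes n}$ has a factor $\Psi=\Phi\otimes\Delta$, which is a Fermat motive over $\bar F$.

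If $G^0=SL_n$, its realization is the determinant line, since this is the only invariant line in $V^{\otimes n}$. The same holds if $G^0=SO_n$. Indeed, the reflection acts on $\Delta$ by $-1$, and the determinant spans the $SO_n$-invariants of $V^{\otimes n}$ with this property.

For $Sp_n$ and $SO_n$, the local system $V^\vee$ is a rank one twist of $V$. Lemma 2.5 then gives $H^\vee\simeq H\otimes\Theta^{-1}$ over $\bar F$, for a Fermat motive $\Theta$. So we may take $b=0$. The invariant form and its dual are induced by morphisms $H\otimes H\to\Theta$ and $\Theta\to H\otimes H$.

The first fundamental theorems of invariant theory [W] now give the following.

* For $SL_n$, the space $M^0_\ell$ is zero unless $a-b=cn$. In that case it is spanned by the images of morphisms $\Psi^{\otimes c}\to M$.
* For $Sp_n$, it is spanned by the images of morphisms $\Theta^{\otimes a/2}\to M$.
* For $SO_n$, it is the sum of the two eigenspaces of the reflection. These are spanned by the images of morphisms from $\Theta^{\otimes a/2}$ and from $\Psi\otimes\Theta^{\otimes(a-n)/2}$ respectively.

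A space is zero if the corresponding exponent is not an integer. In each case the dual invariants are spanned in the same way by morphisms from $M$ to the same Fermat motives.

Since $G^0$ is reductive, invariants and dual invariants are perfectly paired. For $SO_n$ this holds on each eigenspace separately. The homological endomorphisms of a Fermat motive are the scalars. Choosing dual bases therefore gives $u$ and $v$. ∎

### § 7.2 Hodge and Tate classes

We use the following results.

**Theorem A.** *The Hodge conjecture holds for complex CM abelian varieties* [O1]. *Consequently the Tate conjecture holds for CM abelian varieties in characteristic zero* [P] *and for abelian varieties over finite fields* [M1].

A Tate class means a class fixed by an open subgroup of the Galois group of a finitely generated field of definition.

**Theorem 2.** *Let $M$ be of hypergeometric type.*

1. *Let $k=\mathbf C$, and spread $M$ out over a variety $U$ étale over $T$. At a very general point of $U$, every Hodge class of $M$ is algebraic.*
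2. *Let $k$ be the algebraic closure of a finitely generated field. Then every Tate class of $M$ is a $\bar{\mathbf Q}_\ell$-linear combination of algebraic classes.*

*Proof.* (1) After replacing $U$ by a variety étale over it, the correspondences $u,v$ of Theorem 1 extend over $U$. At a very general point, a Hodge class $\xi$ is fixed by a subgroup of finite index of the monodromy group [D1, Proposition 7.5]. Hence $\xi=u(v(\xi))$.

The class $v(\xi)$ is a $\bar{\mathbf Q}$-linear combination of Hodge classes on products of Jacobians of Fermat curves. These Jacobians have complex multiplication, so $v(\xi)$ is algebraic by Theorem A. So is $\xi$. Note that a rational class which is a $\bar{\mathbf Q}$-linear combination of cycle classes is a rational combination of them.

(2) A Tate class $\xi$ lies in $M_\ell^0$. Again $\xi=u(v(\xi))$, where $v(\xi)$ is a Tate class on Fermat motives. Theorem A applies. ∎

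Without Theorem A, this proof shows that every Hodge or Tate class is the image of such a class on Fermat motives under an algebraic correspondence. This is the form of the conclusion in [T].

For the statement on morphisms in the introduction, let $M_1,M_2$ be tensor constructions on hypergeometric motives, and apply Theorem 2 to $M_1^\vee\otimes M_2$. The cycle obtained over $\bar F$ descends to the given base by averaging over a finite Galois group.

### § 7.3 Pencils of hypersurfaces

**Proposition 7.1.** *Let $X$ be a smooth hypersurface $\sum a_ix^{\omega_i}=0$ in a smooth projective toric variety over $\bar F$, with all $a_i\neq0$. Suppose that the lattice of affine relations among the $\omega_i$ is generated by one vector $(l_i)$, whose non-zero entries are invertible in $k$. Suppose also that $f=\prod a_i^{l_i}$ is a monomial. Then $X$ is of hypergeometric type. In particular Theorem 2 applies to every product of such hypersurfaces.*

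*Proof.* Let $O$ be a torus orbit, and let $I$ be the set of terms that do not vanish on $O$. By (1.1),
$$
\mathbf L[X\cap O]=[O]+\int_{O\times\mathbf G_m}e\Big(\sum_{i\in I}b_i\Big),\qquad b_i=a_i\,y\,x^{\omega_i}.
$$
The map $(x,y)\mapsto(b_i)_{i\in I}$ is a translate of a homomorphism of tori. Its image is the coset $\prod b_i^{l_i}=f$ if $I$ contains the support of $(l_i)$. Otherwise its image is all of $\mathbf G_m^I$.

The direct image of the unit under this map has class a power of $\mathbf L-1$ times a finite sum of Kummer classes $\prod b_i^{\kappa_i}$. These Kummer motives become trivial on the $y$-line, so $\sum\kappa_i=0$.

Each term of the integral is thus a power of $\mathbf L-1$ times either $\prod g(\kappa_i)=\pm[\Phi]$ or the value at $f$ of $\mathcal G((l_i,\kappa_i)_{i\in I})$. Apply Proposition 2.2 and sum over the orbits. ∎

*Proof of the Corollary in the introduction.* For the Dwork hypersurface, $(l_i)=(1,\dots,1,-N)$ and $f=(-N\lambda)^{-N}$. So (1) and (2) follow from Proposition 7.1.

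For (3), recall that the geometric monodromy of a smooth projective family has semisimple Lie algebra. By [CT, Theorem 1.1], for all but finitely many $\lambda$ of degree at most $d$, the Galois image on $H^*(X_\lambda,\mathbf Q_\ell)$ is open in the generic image. For such $\lambda$, every Tate class on a power of $X_\lambda$ is the specialization of a Tate class on the same power of the generic fibre. That class is algebraic by Theorem 2, and algebraic cycles specialize. ∎
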